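\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bH}{\mathbf H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\spn}{sp}

\title{Limits, supersaturation, counting, and randomness\\ for every forbidden subposet}
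\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $La(n,P)$ be the maximum size of a family of subsets of $[n]$ with no copy of the poset $P$, and put $M_n=\binom{n}{\lfloor n/2\rfloor}$. Griggs and Lu asked whether $La(n,P)/M_n$ converges for every finite poset $P$. We prove that it does, and that boundedly many middle levels suffice to approximate the limit $\pi(P)$. We then show that the three conjectures of Gerbner, Nagy, Patk\'os and Vizer, which are false as originally stated, hold in the following form.
\begin{itemize}
\item For every connected $P$ there is an integer $\hat x(P)$ such that, for all small $\eps>0$, the minimum number of copies of $P$ in a family of size $(\pi(P)+\eps)M_n$ is $\Theta(n^{\hat x(P)}M_n)$.
\item For every $P$ there are $2^{(\pi(P)+o(1))M_n}$ families in $2^{[n]}$ with no copy of $P$.
\item For every connected $P$ there is a rational $\hat d(P)>0$ such that $n^{-\hat d(P)}$ is the threshold for the largest $P$-free subfamily of a $p$-random family to have size $(\pi(P)+o(1))pM_n$.
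\end{itemize}
All results hold for induced copies too. In particular, we obtain the sharp counting theorem asked for by Jiang, Longbrake and Yepremyan.
\end{abstract}

\section{Introduction}

By Sperner's theorem \cite{Spe}, an antichain in $2^{[n]}$ has at most $M_n=\binom n{\lfloor n/2\rfloor}$ members, and Erd\H os \cite{Erd} found the corresponding bound when a longer chain is excluded. Katona and Tarj\'an \cite{KT} proposed to exclude an arbitrary finite poset $P$. A family $\cG$ of sets is a \textit{copy} of $P$ if some bijection from $P$ to $(\cG,\subseteq)$ preserves order, and it is an \textit{induced copy} if $(\cG,\subseteq)$ is isomorphic to $P$. A family is \textit{(induced) $P$-free} if none of its subfamilies is a(n induced) copy of $P$. We write $La(n,P)$ and $La^*(n,P)$ for the maximum size of a $P$-free and of an induced $P$-free subfamily of $2^{[n]}$. All forbidden posets below have at least two elements.

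Griggs and Lu \cite{GL} asked whether $La(n,P)/M_n$ always has a limit. The expected answer \cite{Bukh,GL} was that the limit is $e(P)$, the largest number of consecutive levels that never contain $P$. Ellis, Ivan and Leader \cite{EIL} refuted this formula, and Tompkins \cite{Tom} has shown that it fails already for the four-element diamond. These examples leave the question of convergence open. In the induced case, Methuku and P\'alv\"olgyi \cite{MP} proved that $La^*(n,P)/M_n$ is bounded. Our first result gives convergence in both cases.

\begin{thm}\label{limit}
For every finite poset $P$, the limits
\[
\pi(P)=\lim_{n\to\infty}\frac{La(n,P)}{M_n}\qquad\text{and}\qquad \pi^*(P)=\lim_{n\to\infty}\frac{La^*(n,P)}{M_n}
\]
exist. Moreover, for every $\eps>0$ there is a $w$ such that for all large $n$, the sets whose size is within $w$ of $n/2$ contain a $P$-free family of size at least $(\pi(P)-\eps)M_n$ and an induced $P$-free family of size at least $(\pi^*(P)-\eps)M_n$.
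\end{thm}

Gerbner, Nagy, Patk\'os and Vizer \cite{GNPV} conjectured supersaturation, counting and random versions of the formula involving $e(P)$, and verified them for some tree posets. After further work in \cite{PT,BGW}, Jiang, Longbrake, Spiro and Yepremyan \cite{JLSY} settled all three for all tree posets. Recently Ai, Liu and Song \cite{ALS} treated posets in which every maximal chain has $h$ elements, with $2^{[n]}$ replaced by its $h$ middle levels. In that setting they proved convergence together with supersaturation, counting and random results. We consider the three problems in turn, for arbitrary posets and in the whole lattice.

\medskip

We begin with supersaturation. For a general poset, Jiang, Longbrake and Yepremyan \cite{JLY} found many induced copies in families that exceed the extremal size by a sufficiently large constant factor. The next theorem applies as soon as the extremal size is exceeded by $\eps M_n$. The \textit{span} of a non-empty family $\cS$ is $\spn(\cS)=|\bigcup\cS\setminus\bigcap\cS|$, and a poset is \textit{connected} if its comparability graph is.

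\begin{thm}\label{super}
For every finite poset $P$ there are reals $\pi(P)=c_1\le c_2\le\dots$ such that the following hold for every integer $s\ge1$, every $\eps>0$ and all large $n$.

(i) Every $\cF\subseteq2^{[n]}$ with $|\cF|\ge(c_s+\eps)M_n$ contains at least $\delta n^sM_n$ copies of $P$, where $\delta=\delta(P,s,\eps)>0$.

(ii) Some $\cF\subseteq2^{[n]}$ with $|\cF|\ge(c_s-\eps)M_n$ contains only $O(n^{s-1}M_n)$ copies of $P$.

\noindent If every copy of $P$ has span at least $s$, then $c_s=\pi(P)$. If $P$ is connected, then $c_s\to\infty$. The analogous statements hold for induced copies, with a sequence starting at $\pi^*(P)$.
\end{thm}

Thus for $c_s<c<c_{s+1}$, the minimum number of copies of $P$ in a family of $\lceil cM_n\rceil$ sets is $\Theta(n^sM_n)$. For connected $P$, the exponent just above the extremal size is $\hat x(P)=\max\{s:c_s=\pi(P)\}$.

As an example, let $D_s$ be the generalized diamond, obtained from an antichain of size $s\ge 2$ by adding a least and a greatest element. Put $m_s=\lceil\log_2(s+2)\rceil$ and $m_s^*=\min\{m:M_m\ge s\}$.

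\begin{cor}\label{diamond}
For every $s\ge2$ and $\eps>0$ there is a $\delta>0$ such that for large $n$, any $(\pi(D_s)+\eps)M_n$ subsets of $[n]$ contain at least $\delta n^{m_s}M_n$ copies of $D_s$, and any $(\pi^*(D_s)+\eps)M_n$ subsets contain at least $\delta n^{m^*_s}M_n$ induced copies of $D_s$.
\end{cor}

The exponents $m_s-1/2$ and $m_s^*-1/2$ were obtained in \cite{GNPV} for certain ranges of $s$, in which $\pi(D_s)=m_s$ and $\pi^*(D_s)=m_s^*$, respectively. In those ranges Corollary~\ref{diamond} supplies the missing factor $\sqrt n$ and proves the supersaturation conjecture of \cite{GNPV} in its original form.

\medskip

Next we count $P$-free families. The subfamilies of one extremal family give the lower bounds $2^{La(n,P)}$ and $2^{La^*(n,P)}$. Jiang, Longbrake and Yepremyan \cite{JLY} proved that the number of induced $P$-free families is $2^{O(La^*(n,P))}$ if $P$ is not an antichain, with an implied constant depending on $P$, and they asked for the sharp constant.

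\begin{thm}\label{count}
For every finite poset $P$, the lattice $2^{[n]}$ has $2^{(\pi(P)+o(1))M_n}$ subfamilies that are $P$-free and $2^{(\pi^*(P)+o(1))M_n}$ that are induced $P$-free. If $P$ is not an antichain, these numbers are $2^{(1+o(1))La(n,P)}$ and $2^{(1+o(1))La^*(n,P)}$.
\end{thm}

Finally, let $\cP(n,p)$ contain each subset of $[n]$ independently with probability $p$. As usual, w.h.p.\ means with probability tending to 1. The threshold for the random version is $1/n$ for chains, by Balogh, Mycroft and Treglown \cite{BMT} and Collares and Morris \cite{CM}, and more generally for tree posets \cite{JLSY}. Inside $h$ middle levels, \cite{ALS} gives upper and lower bounds on the threshold, which need not coincide.

\begin{thm}\label{random}
Let $P$ be a finite poset, and let $0=\alpha_0<\alpha_1<\dots$ be the non-negative rationals with denominator less than $|P|$. There are reals $\pi(P)=\rho_1\le\rho_2\le\dots$ such that the following hold for every $i\ge1$, provided $pM_n\to\infty$.

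(i) If $p=\omega(n^{-\alpha_i})$, then w.h.p.\ every $P$-free subfamily of $\cP(n,p)$ has size at most $(\rho_i+o(1))pM_n$.

(ii) If $i=1$ or $p=o(n^{-\alpha_{i-1}})$, then w.h.p.\ $\cP(n,p)$ has a $P$-free subfamily of size at least $(\rho_i-o(1))pM_n$.

\noindent If $P$ is connected, then $\rho_i\to\infty$. The analogous statements hold for induced $P$-free families, with a sequence starting at $\pi^*(P)$.
\end{thm}

For connected $P$, put $\hat d(P)=\max\{\alpha_i:\rho_i=\pi(P)\}$. The largest $P$-free subfamily of $\cP(n,p)$ then has size $(\pi(P)+o(1))pM_n$ w.h.p.\ if $p=\omega(n^{-\hat d(P)})$, and it is larger by a constant factor if $p=o(n^{-\hat d(P)})$ and $pM_n\to\infty$. The constants $c_s$ and $\rho_i$ are limits of extremal problems described in Section 3. We do not determine their values, or that of $\pi(P)$, in general.

\medskip

For families in boundedly many levels, results of this kind follow by averaging over small sublattices, as in \cite{ALS}. The difficulty is that a large $P$-free family may be spread thinly over $\sqrt n$ levels. We show that such a family lies close to the boundaries of a bounded number of up-sets. We then sample many sections of each boundary and combine them by repeatedly taking medians of three. This compresses the family into boundedly many levels, loses almost no Lubell mass, and creates no new induced subposet.

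Section 2 collects the tools, including the lemmas behind these two steps. The theorems are proved in the three subsections of Section 3.

\section{Preliminaries}

Throughout, $n$ is large in terms of all other parameters. Let $\cW_n$ be the family of sets $X\subseteq[n]$ with $||X|-n/2|\le n^{2/3}$. We write $Y_0\subset Y_1\subset\dots\subset Y_n$ for a uniformly random maximal chain of $2^{[n]}$. The \textit{Lubell mass} $\lambda_n(\cF)=\sum_{X\in\cF}\binom n{|X|}^{-1}$ is the expected number of indices $s$ with $Y_s\in\cF$. For a non-empty up-set $\cU$, the \textit{entry time} is the least $s$ with $Y_s\in\cU$.

For an interval $Q=[A,B]=\{X:A\subseteq X\subseteq B\}$, the elements of $B\setminus A$ are called \textit{free}, their number $N$ is the \textit{dimension} of $Q$, and $|X\setminus A|$ is the \textit{rank} of $X$ in $Q$. We identify $Q$ with $2^{B\setminus A}$ and write $\lambda_Q$ for its Lubell mass. A set is \textit{$\eta$-central} in $Q$ if its rank lies in $[\eta N,(1-\eta)N]$.

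The first tool is the higher-dimensional form of the Marcus--Tardos theorem. It was first applied to forbidden subposets in \cite{MP}.

\begin{thm}[Klazar, Marcus \cite{KM}]\label{km}
Let $<_1,\dots,<_{d+1}$ be linear orders on a finite set $\cA$, where $d\ge1$. There is a $C$ such that for all $L$, every subset of $[L]^{d+1}$ with more than $CL^d$ points contains points $v^A$, $A\in\cA$, for which $A<_lB$ implies $v^A_l<v^B_l$ for every $l\in[d+1]$.
\end{thm}

The second is the hypergraph container lemma; see also Saxton and Thomason \cite{ST}.

\begin{thm}[Balogh, Morris, Samotij {\cite[Proposition 3.1]{BMS}}]\label{bms}
For every $k\ge2$ and $C>0$ there is a $\delta>0$ with the following property. Let $V$ be a finite set and $k/|V|\le q<1$. Consider a $k$-uniform hypergraph on $V$ with $e>0$ edges, in which each $j$-set lies in at most $Cq^{j-1}e/|V|$ edges for $1\le j\le k$. Then there is a map $f:2^V\to2^V$ such that every independent set $I$ has a subset $T$ with
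\[
|T|\le kq|V|,\qquad I\subseteq T\cup f(T),\qquad |f(T)|\le(1-\delta)|V|.
\]
\end{thm}

\begin{cor}\label{container}
Let $k,C,V,q$ be as above, and let $H$ be a random $k$-subset of $V$ with $\PP(S\subseteq H)\le Cq^{|S|-1}/|V|$ for all non-empty $S$. Then the conclusion of Theorem~\ref{bms} holds, with some $\delta=\delta(k,C)>0$, for the sets $I\subseteq V$ that contain no possible value of $H$.
\end{cor}

\begin{proof}
Make each $k$-set $K$ an edge independently with probability $\PP(H=K)|V|q^{1-k}/C\le1$. Given that $K$ is an edge, each non-empty $S\subseteq K$ has expected degree at most $2q^{|S|-k}$. Delete every edge that contains a non-empty set $S$ of degree more than $2^{k+2}q^{|S|-k}$. By Markov's inequality an edge survives with probability at least $1/2$, so in some outcome at least $|V|q^{1-k}/(2C)$ edges survive. Apply Theorem~\ref{bms} to them, with constant $2^{k+3}C$.
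\end{proof}

The next lemma says that fixing a few random coordinates hardly changes the Lubell mass.

\begin{lemma}\label{sample}
Fix $\eta>0$, an integer $r$ and $J\subseteq[r]$. Let $\cB\subseteq2^{[N]}$ consist of $\eta$-central sets. Choose distinct $e_1,\dots,e_r\in[N]$ uniformly at random, put $x=\{e_j:j\in J\}$, and let $\cB^x=\{Z\subseteq[N]\setminus\{e_1,\dots,e_r\}:x\cup Z\in\cB\}$. Then, uniformly in $\cB$ as $N\to\infty$,
\[
\EE\,|\lambda_{N-r}(\cB^x)-\lambda_N(\cB)|=o(\lambda_N(\cB)+1).
\]
\end{lemma}

\begin{proof}
It is enough to treat $r=1$, since that case can be applied $r$ times with $\eta/2$ in place of $\eta$. Let $Y$ be a uniform $t$-subset of $[N]$, suppose $a_t=\PP(Y\in\cB)>0$, and put $p_i=\PP(i\in Y\mid Y\in\cB)$. If $e_1=i$, then the level of $\cB^x$ that comes from level $t$ has density $a_tp_iN/t$ or $a_t(1-p_i)N/(N-t)$. Both differ from $a_t$ by at most $a_t|p_i-t/N|/\eta$. Let $I=\{i:p_i>t/N\}$. As $\sum_ip_i=t$,
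\[
a_t\sum_{i=1}^N\Big|p_i-\frac tN\Big|=2\,\EE\Big[\Big(|Y\cap I|-\frac{t|I|}N\Big)\mathbf 1_{Y\in\cB}\Big]\le2a_tN^{2/3}+2Ne^{-2N^{1/3}},
\]
by Hoeffding's bound $\PP(|Y\cap I|-t|I|/N\ge u)\le e^{-2u^2/t}$. Divide by $\eta N$ and sum over $t$.
\end{proof}

To handle all our problems at once, we use the following notion. A family $\cB$ is a \textit{lift} of a family $\cA$ if, for some set $D$, the map $B\mapsto B\cap D$ is an order isomorphism from $\cB$ onto a family that differs from $\cA$ only by a renaming of elements. A lift of a lift is a lift. Lifting preserves the induced poset and does not decrease the span of any subfamily. In the next two lemmas $\cA$ is a fixed family of $h\ge2$ finite sets, and we may assume $\bigcup\cA=[d]$.

\begin{lemma}\label{meet}
There is a $C=C(\cA)$ such that for every fixed $N\ge2d$, if $\cF\subseteq\cW_n$ contains no lift of $\cA$, then
\[
\sum_{t=0}^{n-N}\PP\big([Y_t,Y_{t+N}]\cap\cF\ne\emptyset\big)\le CN.
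\]
In particular, $\lambda_n(\cF)\le C_0:=2dC$.
\end{lemma}

\begin{proof}
For $l\in[d]$, let $<_l$ be a linear extension of $(\cA,\subseteq)$ in which the sets missing $l$ precede the sets containing $l$. Let $<_{d+1}$ be any linear extension, and take $C$ from Theorem~\ref{km}.

Put $L=\lceil n^{3/4}\rceil$ and order $[n]$ at random. Cut the first $dL$ elements into $d$ lists of length $L$, and let $Z_u$ consist of the first $u$ of the other elements. For $g\in[L]^d$, let $X_g$ be the union of the initial segments of the lists with lengths $g_1,\dots,g_d$. The interval $Q(g,u)=[X_g\cup Z_u,X_g\cup Z_{u+N}]$ is distributed as $[Y_t,Y_{t+N}]$ with $t=u+|X_g|$. The values of $t$ that contribute to our sum correspond to values of $u$ between $n/2-n^{2/3}-N-dL$ and $n/2+n^{2/3}$. Since $N\ge 2d$, these are covered by $NL$ consecutive integers, which we split into $N$ progressions of length $L$ and difference $N$.

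Let $u_1<\dots<u_L$ be one of the progressions. We claim that $Q(g,u_j)$ meets $\cF$ for at most $CL^d$ points $(g,j)\in[L]^{d+1}$. Otherwise take the points $v^A$ given by Theorem~\ref{km}, and choose $F_A\in\cF$ in the interval of $v^A$. If $A\subsetneq B$, then $v^A$ is smaller than $v^B$ in every coordinate, so $F_A\subseteq F_B$. Also, the element in position $\min\{v_l^A:l\in A\}$ of the $l$th list belongs to $F_A$ exactly when $l\in A$. Hence the sets $F_A$ form a lift of $\cA$, a contradiction.

Summing over the progressions and taking expectations shows that $L^d$ times our sum is at most $NCL^d$. The last assertion is the case $N=2d$.
\end{proof}

\begin{lemma}\label{upsets}
For every $\eps>0$ there is an integer $K_0=K_0(\cA,\eps)$ with the following property. If $\cF\subseteq\cW_n$ contains no lift of $\cA$, then there are at most $h$ non-empty up-sets $\cU_j\subseteq2^{[n]}$ whose entry times $\tau_j$ satisfy
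\[
\EE\,\big|\{s:Y_s\in\cF\text{ and }|s-\tau_j|>K_0\text{ for all }j\}\big|\le\eps.
\]
\end{lemma}

\begin{proof}
Let $0<\eta<1/10$ satisfy $(4C_0+C)\eta\le\eps$, and let $N$ be large in terms of $\eta$ and $d$. For a $d$-set $D\subseteq[n]$, call an interval $Q$ \textit{$D$-full} if $\{X\cap D:X\in\cF\cap Q\}=2^D$. We first find a $D$ such that
\begin{equation}\label{full}
\EE\,\big|\{s:Y_s\in\cF\text{ and }[Y_{s-N}\setminus D,\,Y_{s+N}\cup D]\text{ is not $D$-full}\}\big|\le\eps.
\end{equation}

Call an $N$-dimensional interval $Q$ \textit{rich} if the $\eta$-central members of $\cF\cap Q$ have $\lambda_Q$-mass at least $\eta$. By Lemma~\ref{sample}, a rich interval is $D$-full for all but an $o(1)$ proportion of the $d$-sets $D$ of its free elements, as $N\to\infty$.

Given $X\in\cF$, choose $a\in\{0,\dots,N\}$ uniformly, and then choose uniformly an $N$-dimensional interval $Q$ in which $X$ has rank $a$. The probability that $X$ is not $\eta$-central in $Q$ is at most $3\eta$. Conditional on $Y_s=X$, the interval $[Y_{s-a},Y_{s-a+N}]$ has the distribution of $Q$. Grouping terms by $t=s-a$, we get
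\[
\sum_{X\in\cF}\frac{\PP(X\text{ is $\eta$-central in }Q,\ Q\text{ is not rich})}{\binom n{|X|}}
\le\frac\eta{N+1}\sum_t\PP\big([Y_t,Y_{t+N}]\cap\cF\neq\emptyset\big)\le\eta C.
\]

Now fix $X$ and $a\in[\eta N,(1-\eta)N]$. We can generate $Q$ as follows. Take a uniform $d$-set $D\subseteq[n]$ and an independent uniform maximal chain with $Y_s=X$, and put $j=|D\cap X|$. Declare free the elements of $D$, the first $a-j$ elements outside $D$ that the chain loses going down from $X$, and the first $N-a-(d-j)$ elements outside $D$ that it gains going up. Then $Q\subseteq[Y_{s-N}\setminus D,Y_{s+N}\cup D]$. By symmetry $Q$ has the required distribution, and given $Q$ and $j$, the set $D$ is uniform among the $d$-sets of free elements that meet $X$ in $j$ elements. These make up a proportion at least $(\eta/2)^d$ of all $d$-sets of free elements. So given a rich $Q$, the probability that it is not $D$-full is at most $\eta$. Altogether, the left side of \eqref{full} has average at most $3\eta C_0+\eta C+\eta C_0\le\eps$ over $D$. Fix a $D$ satisfying \eqref{full}.

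For $Y\subseteq[n]$, let $r(Y)$ be the largest $r$ for which there are $B_0\subseteq\dots\subseteq B_r\subseteq Y\setminus D$ such that every $[B_{i-1},B_i\cup D]$ is $D$-full. We have $r(Y)<h$. Indeed, otherwise identify $D$ with $[d]$, list $\cA$ as $A_1,\dots,A_h$ in non-decreasing order of size, and choose $F_i\in\cF\cap[B_{i-1},B_i\cup D]$ with $F_i\cap D=A_i$. The sets $F_i\setminus D$ increase with $i$, so the $F_i$ form a lift of $\cA$.

The families $\cU_j=\{Y:r(Y)\ge j\}$, $1\le j<h$, are up-sets, and we discard the empty ones. If $[Y_{s-N}\setminus D,Y_{s+N}\cup D]$ is $D$-full, then appending $Y_{s+N}\setminus D$ to an optimal sequence for $Y_{s-N}$ shows that $r(Y_{s+N})>r(Y_{s-N})$. In that case $|s-\tau_j|\le N$ for some $j$, so we can take $K_0=N$.
\end{proof}

The last lemma performs the compression. Sharpening a threshold by composing a small monotone function with itself is a classical idea, used by Moore and Shannon \cite{MS} and by Valiant \cite{Val}. Here we also have to keep track of a family that lies on the threshold.

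\begin{lemma}\label{flat}
For all $A>0$ and $\eta>0$ there is an integer $w=w(A,\eta)$ with the following property. Let $m,t$ be integers with $w\le t\le m-w$, and let $\mu$ be a finite measure on a finite set $\Omega$. For each $z\in\Omega$ let $\sigma_z:2^{[m]}\to\{-1,0,1\}$ be non-decreasing, and let $\cG_z\subseteq\sigma_z^{-1}(0)$. Suppose that there are reals $b$, $g$ and $\kappa\ge0$ such that for every $x\subseteq[m]$,
\begin{gather*}
\mu\{z:\sigma_z(x)=1\}\ge b+\kappa|x|-A,\qquad \mu\{z:\sigma_z(x)\ge0\}\le b+\kappa|x|+A,\\
\mu\{z:x\in\cG_z\}\ge g.
\end{gather*}
Then there is a family $\cG\subseteq2^{[m]}$ of sets with sizes in $[t-w,t+w]$ such that
\[
\lambda_m(\cG)\ge\frac g{\kappa+\eta}-\eta,
\]
and a labelling $z:\cG\to\Omega$ such that $x\in\cG_{z(x)}$ for all $x\in\cG$, and comparable members of $\cG$ have equal labels.
\end{lemma}

\begin{proof}
We may assume $g>0$. We first normalize by adding new points to $\Omega$. They all have empty families $\cG_z$, so they will not occur as labels. For each $j\in[m]$, add a point of measure $\eta$ whose function is $1$ for $|x|\ge j$ and $-1$ otherwise. This replaces $\kappa$ by $\kappa+\eta$. After dividing $\mu$ and $b$ by $\kappa+\eta$, the hypotheses hold with $1$, $B=\lceil A/\eta\rceil$ and $\gamma=g/(\kappa+\eta)$ in place of $\kappa$, $A$ and $g$. They imply that $r=\gamma/(2B)\le1$.

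Put $\beta=w^{-2/3}(2/3)^\ell$, where $w$ is chosen below and $\ell$ is large in terms of everything else. Add two points carrying the constant functions $1$ and $-1$, with measures chosen so that the total measure becomes $1/\beta$ and $b+t$ becomes $1/(2\beta)$. This is possible for large $\ell$. Then $\beta\mu$ is a probability measure. Write $p_u=1/2+\beta u$. For $|x|=t+u$ with $|u|\le w$, a random $z$ satisfies
\[
\PP(\sigma_z(x)=1)\ge p_{u-B},\qquad\PP(\sigma_z(x)\ge0)\le p_{u+B},\qquad\PP(x\in\cG_z)\ge\gamma\beta,
\]
and $p_{u\pm B}\in[0,1]$.

We define random pairs $(\sigma,\cG)$ of generations $0,1,\dots,\ell$, where $\sigma$ is non-decreasing and $\cG\subseteq\sigma^{-1}(0)$ is labelled as in the statement. Generation 0 is $(\sigma_z,\cG_z)$ with all labels equal to $z$. Given three independent pairs $(\sigma_i,\cG_i)$ of one generation, a pair of the next is obtained as follows. Let $\sigma$ be the pointwise median of $\sigma_1,\sigma_2,\sigma_3$. Put $x$ in $\cG$ if $x\in\cG_i$ for some $i$ and the other two functions take the values $1$ and $-1$ at $x$, in either order. The set $x$ keeps its label from $\cG_i$. If $x\subseteq y$ both belong to $\cG$, then $\sigma_i(x)\le\sigma_i(y)$ for all $i$, and both triples of values sum to 0. So the triples coincide, $x$ and $y$ come from the same $\cG_i$, and their labels agree.

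Fix $x$ with $|x|=t+u$. Let $f(a)=3a^2-2a^3$, and let $f^l$ be its $l$th iterate. Put $a_l=f^l(p_{u-B})$, $b_l=f^l(p_{u+B})$ and $\Delta_l=b_l-a_l$. As $0\le f'\le3/2$ on $[0,1]$, generation $l$ satisfies
\[
\PP(\sigma(x)=1)\ge a_l,\qquad\PP(\sigma(x)=-1)\ge1-b_l,\qquad0\le\Delta_l\le\delta_l:=2B\beta(3/2)^l.
\]
We claim that $y_l=\PP(x\in\cG)$ is at least $r\Delta_l-4\delta_l^2$. This holds for $l=0$. Expanding $f(b_l)-f(a_l)$ gives
\[
6a_l(1-b_l)\Delta_l=\Delta_{l+1}-3\Delta_l^2+2\Delta_l^3,
\]
and $6a_l(1-b_l)\le3/2$. Therefore, by independence and induction,
\[
y_{l+1}\ge6a_l(1-b_l)y_l\ge r\Delta_{l+1}-3\delta_l^2-6\delta_l^2=r\Delta_{l+1}-4\delta_{l+1}^2.
\]
Now sum the claim for $l=\ell$ over $-w\le u\le w$. The sum telescopes, $f(1-a)=1-f(a)$, and $\delta_\ell=2Bw^{-2/3}$. Writing $\xi=1-f^\ell(p_{w-B})$, we obtain for generation $\ell$ that
\begin{equation}\label{median}
\EE\lambda_m(\cG)\ge2Br(1-2\xi)-4(2w+1)\delta_\ell^2\ge\gamma-4B\xi-48B^2w^{-1/3}.
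\end{equation}

It remains to make $\xi$ small. We have $f(\frac12+v)=\frac12+\frac32v(1-\frac43v^2)$. If $v_0=\frac14(2/3)^i$ and $v_l=f^l(\frac12+v_0)-\frac12$, then $0\le v_l\le\frac14(2/3)^{i-l}$, and so
\[
v_i\ge\frac14\Big(1-\frac43\sum_{l<i}v_l^2\Big)\ge\frac15.
\]
The iterates of $f$ at $7/10$ tend to 1, so $f^j(7/10)\ge1-\eta/(8B)$ for some $j=j(A,\eta)$. Choose $w$ with $(w-B)w^{-2/3}\ge\frac14(3/2)^j$ and $48B^2w^{-1/3}\le\eta/2$. Taking $i=\ell-j$ shows that $\xi\le\eta/(8B)$. By \eqref{median}, some outcome has $\lambda_m(\cG)\ge\gamma-\eta$.
\end{proof}

\section{Proofs}

\subsection{Lift-closed classes and the limit - Theorem \ref{limit}}

A \textit{lift-closed class} is a non-empty class $\bH$ of families, each consisting of $k\ge2$ finite sets, that contains every lift of each of its members. The copies of a poset form such a class, and so do its induced copies. A family is \textit{$\bH$-free} if it has no subfamily in $\bH$. Let $\Lambda(m,w)$ be the maximum of $\lambda_m(\cG)$ over the $\bH$-free families $\cG\subseteq2^{[m]}$ whose sets have size within $w$ of $m/2$, and define
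\[
\pi(\bH)=\sup_w\ \liminf_{m\to\infty}\Lambda(m,w).
\]
This is finite by Lemma~\ref{meet}. The main step is to show that $\pi(\bH)$ also controls families that occupy many levels.

\begin{proposition}\label{tube}
Let $\bH$ be a lift-closed class, $\cA\in\bH$ and $\eps>0$. There is an $N_0$ such that the following holds for large $n$. Suppose that $\cF\subseteq\cW_n$ contains no lift of $\cA$ and $\lambda_n(\cF)\ge\pi(\bH)+\eps$. Then there is a random family $\Theta\subseteq2^{[n]}$ such that
\begin{itemize}
\item the distribution of $\Theta$ is invariant under the permutations of $[n]$;
\item $\Theta$ always has at most $N_0$ sets of each size;
\item with probability at least $1/N_0$, the family $\cF\cap\Theta$ contains a member of $\bH$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: the parameters.} Write $\pi=\pi(\bH)$ and $h=|\cA|$. Choose $\eta<1/10$ such that $1/\eta$ is a positive integer and
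\begin{equation}\label{eta}
(1-5\eta)(\pi+\eps)-9\eta\ge\pi+3\eps/4,\qquad2h\eta<\eps/4.
\end{equation}
Lemma~\ref{upsets}, applied with error $\eta$, gives $K_0$ and up-sets $\cU_j$ with entry times $\tau_j$.

With each positive integer $K$ we associate the following numbers, none of which depends on $n$ or $\cF$. Let $K'=K_0+K+1$, let $w=w(4K'+3,\eta)$ be given by Lemma~\ref{flat}, and let $w'=h(2w+1)$. Choose $m\ge2w'$ with
\begin{equation}\label{m}
\Lambda(m,w')\le\pi+\eps/4.
\end{equation}
Put $c=\eps\eta/(32hK')$ and $R=\lceil m(m/\eta+1)^h/c\rceil$. Finally, let $T$ be sufficiently large in terms of all these numbers, and put $N=N(K)=T+R$. In particular $K<N\le2T$ and $\eta N\ge12K'$.

Consider the sequence $K_1=1$, $K_{l+1}=N(K_l)$. Each difference $|\tau_i-\tau_j|$ lies in at most one of the intervals $(K_l,K_{l+1}]$. Hence one of the first $h^3(2K_0+1)/\eta$ terms is a number $K$ for which
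\[
\PP\big(K<|\tau_i-\tau_j|\le N(K)\text{ for some }i,j\big)\le\frac\eta{h(2K_0+1)}.
\]
Fix this $K$ and the numbers associated with it. They range over a finite set that depends only on $\bH$, $\cA$ and $\eps$. Call an index $s$ with $Y_s\in\cF$ \textit{exceptional} if it is farther than $K_0$ from every $\tau_j$, or if the event in the last display occurs. At most $h(2K_0+1)$ indices are within $K_0$ of an entry time, so the expected number of exceptional indices is at most $2\eta$.

Now order $[n]$ at random. Let $E=\{e_1,\dots,e_R\}$ consist of the first $R$ elements, and let $Z_t$ consist of the next $t$. Independently choose a uniform residue class modulo $T$, and let $\Gamma$ be the set of its members in $[0,n-N]$. Define
\[
Q_t=[Z_t,\,Z_{t+T}\cup E],\qquad\Theta=\bigcup_{t\in\Gamma}Q_t.
\]
The distribution of $\Theta$ is invariant, and $\Theta$ has at most $3\cdot2^N$ sets of each size. We will show that $\cF\cap\Theta$ contains a member of $\bH$ with probability at least $c$. Note that $(Z_t,Z_{t+T},Z_{t+T}\cup E)$ is distributed as $(Y_t,Y_{t+T},Y_{t+N})$. Also, given $Q_t$, the sequence $e_1,\dots,e_R$ is a uniform sequence of distinct free elements of $Q_t$.

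\medskip
\textbf{Step 2: one boundary in each interval.} For an $N$-dimensional interval $Q=[A,B]$, let $J(Q)=\{j:A\notin\cU_j,\ B\in\cU_j\}$, and call $Q$ \textit{active} if $J(Q)\ne\emptyset$. For active $Q$ we define an up-set $\cV_Q$ of $Q$. It contains no set of rank less than $\eta N/2$ and every set of rank more than $(1-\eta/2)N$, and on the other ranks it agrees with $\bigcup_{j\in J(Q)}\cU_j$.

Order the free elements of $Q$ at random. For $X\in Q$, obtain $X^-$ by deleting the first $K'$ free elements that lie in $X$, and $X^+$ by adding the first $K'$ that do not; if there are fewer than $K'$, use all of them. Put
\[
\sigma_Q(X)=\begin{cases}1&\text{if }\PP(X^-\in\cV_Q)>1/2,\\-1&\text{if }\PP(X^+\notin\cV_Q)>1/2,\\0&\text{otherwise.}\end{cases}
\]
The first case implies $X\in\cV_Q$ and the second implies $X\notin\cV_Q$. For each ordering, the maps $X\mapsto X^\pm$ preserve inclusion, so $\sigma_Q$ is non-decreasing.

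Let $\cN_Q=\sigma_Q^{-1}(0)$. If $X\in\cN_Q$ has rank $a$, then with probability at least $1/2$ a uniform maximal chain of $Q$ through $X$ enters $\cV_Q$ at a rank in $(a-K',a+K']$. For each chain there are at most $2K'$ such values of $a$. Therefore
\begin{equation}\label{thin}
\lambda_Q(\cN_Q)\le4K'.
\end{equation}
Let $\cG_Q$ consist of the $\eta$-central members of $\cF\cap\cN_Q$, and let $g(Q)=\lambda_Q(\cG_Q)$. For inactive $Q$ put $\cG_Q=\emptyset$ and $g(Q)=0$. We claim that
\begin{equation}\label{mass}
\EE\sum_{t\in\Gamma}g(Q_t)=\frac1T\sum_{t=0}^{n-N}\EE\,g([Y_t,Y_{t+N}])\ge(1-3\eta)\lambda_n(\cF)-8\eta.
\end{equation}

To see this, consider the pairs $(t,s)$ for which $Y_s\in\cF$ and $Y_s$ is $\eta$-central in $Q=[Y_t,Y_{t+N}]$. Each $s$ with $Y_s\in\cF$ lies in at least $(1-3\eta)T$ and at most $2T$ such pairs. Call a pair \textit{close} if $Q$ is active, $Y_{s-K'}\notin\cV_Q$ and $Y_{s+K'}\in\cV_Q$. If $s$ is not exceptional, then the pair is close. Indeed, some $\tau_j$ is within $K_0$ of $s$, and this $j$ belongs to $J(Q)$. Every $i\in J(Q)$ has $|\tau_i-\tau_j|\le N$, hence $|\tau_i-\tau_j|\le K$, and so $|\tau_i-s|<K'$. Thus the expected number of pairs that are not close is at most $4\eta T$.

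On the other hand, given $Q$ and $Y_s\notin\cG_Q$, the pair fails to be close with probability at least $1/2$, by the definition of $\sigma_Q$. So the expected number of pairs with $Y_s\notin\cG_Q$ is at most $8\eta T$. This proves \eqref{mass}.

\medskip
\textbf{Step 3: the slopes of a boundary.} Let $Q$ be active. For a free element $i$, let
\[
\cD_i=\{X\in Q:i\notin X,\ X\notin\cV_Q,\ X\cup\{i\}\in\cV_Q\},
\]
and let $\kappa_i(Q)$ be the Lubell mass of $\cD_i$ in the $(N-1)$-dimensional interval $\{X\in Q:i\notin X\}$. Then $\kappa_i(Q)/N$ is the probability that a uniform maximal chain of $Q$ enters $\cV_Q$ by gaining $i$. Hence the numbers $\kappa_i(Q)$ have average 1.

For $\cB\subseteq Q_t$ and $x\subseteq E$, let $\cB^x=\{Z\in[Z_t,Z_{t+T}]:x\cup Z\in\cB\}$, and let $\mu_t$ denote the Lubell mass in $[Z_t,Z_{t+T}]$. Call an index $t\in\Gamma$ with $Q=Q_t$ active \textit{good} if the following hold.
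\begin{enumerate}
\item[(a)] $Z_t\notin\cU_j$ and $Z_{t+T}\in\cU_j$ for some $j$.
\item[(b)] $\mu_t(\cG_Q^x)\ge g(Q)-\eta^2$ and $\mu_t(\cN_Q^x)\le4K'+1$ for all $x\subseteq E$.
\item[(c)] $|\mu_t(\cV_Q^{x\cup\{i\}})-\mu_t(\cV_Q^x)-\kappa_i(Q)|\le1/m$ for all $x\subseteq E$ and all $i\in E\setminus x$ with $\kappa_i(Q)\le1/\eta$.
\end{enumerate}
By (a), there are at most $h$ good indices.

The expected number of $t\in\Gamma$ with $Q_t$ active is at most $hN/T\le2h$. If such a $t$ violates (a), then some $\cU_j$ contains $Z_{t+T}\cup E$ but not $Z_{t+T}$. The expected number of these $t$ is at most $hR/T$. Given an active $Q_t=Q$, conditions (b) and (c) fail with probability $o(1)$ as $T\to\infty$, uniformly in $Q$. For (b) this follows from \eqref{thin}, Lemma~\ref{sample} and Markov's inequality. For (c), condition on $e_l=i$ and apply the same lemma to $\cD_i$ and the other $R-1$ elements, noting that $\cD_i^x=\cV_Q^{x\cup\{i\}}\setminus\cV_Q^x$. The lemma applies because, by the definition of $\cV_Q$, the families $\cN_Q$ and $\cD_i$ consist of $(\eta/3)$-central sets. So for sufficiently large $T$, the expected number of active indices that are not good is at most $\eta^2/(4K')$.

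The function $\varphi(\kappa)=\max\{1/(\kappa+\eta)-\eta,\,0\}$ is convex on $[0,\infty)$ and at most $1/\eta$. It vanishes for $\kappa\ge1/\eta$, and $\varphi(1)\ge1-2\eta$. For $i\in E$ put
\[
v(i)=\sum_{t\text{ good}}g(Q_t)\,\varphi(\kappa_i(Q_t)).
\]
Every term is at most $4K'/\eta$. By Jensen's inequality, $\EE[\varphi(\kappa_{e_l}(Q_t))\mid Q_t]\ge1-2\eta$ when $Q_t$ is active. The active indices that are not good would contribute at most $\eta$ in expectation. So \eqref{mass} and \eqref{eta} give, for each $l\in[R]$,
\[
\EE\,v(e_l)\ge(1-5\eta)\lambda_n(\cF)-9\eta\ge\pi+3\eps/4.
\]
As $v(e_l)\le4hK'/\eta$, it follows that $v(e_l)\ge\pi+\eps/2$ with probability at least $2c$. Hence, with probability at least $c$, at least $cR$ elements $i\in E$ satisfy $v(i)\ge\pi+\eps/2$. Fix such an outcome.

\medskip
\textbf{Step 4: compressing and lifting back.} Classify these elements $i$ by the values of $\lfloor m\min\{\kappa_i(Q_t),1/\eta\}\rfloor$ for the good indices $t$. There are at most $(m/\eta+1)^h$ classes, so some class contains an $m$-set $E_0$. Fix $i_0\in E_0$.

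Let $t$ be good, and suppose that $Q=Q_t$ satisfies $\kappa:=\kappa_{i_0}(Q)<1/\eta$. Then every $i\in E_0$ has $\kappa_i(Q)<1/\eta$ and $|\kappa_i(Q)-\kappa|\le1/m$. Adding the elements of $x$ one at a time and using (c), we get
\[
\big|\mu_t(\cV_Q^x)-\mu_t(\cV_Q^\emptyset)-\kappa|x|\big|\le2\qquad\text{for all }x\subseteq E_0.
\]
Outside $\cN_Q$, the function $\sigma_Q$ equals $1$ on $\cV_Q$ and $-1$ elsewhere. Together with (b), this shows that Lemma~\ref{flat} applies in $2^{E_0}$ with
\[
\Omega=[Z_t,Z_{t+T}],\qquad\mu=\mu_t,\qquad\sigma_Z(x)=\sigma_Q(x\cup Z),\qquad\cG_Z=\{x:x\cup Z\in\cG_Q\},
\]
and with $A=4K'+3$, $b=\mu_t(\cV_Q^\emptyset)$ and $g=g(Q)-\eta^2$. In any prescribed block of $2w+1$ consecutive levels of $2^{E_0}$, it yields a labelled family of Lubell mass at least $g(Q)\varphi(\kappa)-2\eta$.

Assign disjoint blocks within distance $w'$ of $m/2$ to the at most $h$ indices $t$ under consideration, with higher blocks for larger $t$. The union $\cG$ of the resulting families satisfies
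\[
\lambda_m(\cG)\ge v(i_0)-2h\eta>\pi+\eps/4.
\]
By \eqref{m}, it contains some $\cH\in\bH$.

Let $Z(x)$ be the label of $x\in\cG$, so that $x\cup Z(x)\in\cF\cap\Theta$. If $x\subseteq y$ belong to the same block, then $Z(x)=Z(y)$. If they belong to the blocks of $t$ and $t'\ne t$, then $t<t'$ and $Z(x)\subseteq Z_{t+T}\subseteq Z_{t'}\subseteq Z(y)$. Thus $x\mapsto x\cup Z(x)$ preserves inclusion, and intersecting with $E_0$ inverts it. The image of $\cH$ is therefore a lift of $\cH$, and so a member of $\bH$ inside $\cF\cap\Theta$.
\end{proof}

All our theorems follow from the next statement. The use of random intervals to control codegrees in terms of spans comes from \cite{JLY}.

\begin{thm}\label{spread}
Let $\bH$ be a lift-closed class, $s$ a positive integer and $\eps>0$. There is a $C$ such that for large $n$ and every $\cF\subseteq2^{[n]}$ with $|\cF|\ge(\pi(\bH)+\eps)M_n$, there is a random member $\cH\subseteq\cF$ of $\bH$ satisfying
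\begin{equation}\label{spreadbound}
\PP(\cS\subseteq\cH)\le\frac{C\,n^{-\min\{\spn(\cS),s\}}}{M_n}\qquad\text{for every non-empty }\cS\subseteq\cF.
\end{equation}
\end{thm}

\begin{proof}
Write $\pi=\pi(\bH)$. Obtain $\cA\in\bH$ from an arbitrary member of $\bH$ by replacing each element of its ground set with $20s$ copies. Any two sets in a lift of $\cA$ then differ in at least $20s$ elements. Let $C_0$ be given by Lemma~\ref{meet} for $\cA$. Discarding $o(M_n)$ sets, we may assume that $||X|-n/2|\le n^{0.55}$ for all $X\in\cF$, and that $|\cF|\ge(\pi+3\eps/4)M_n$.

Let $n_1=\lceil n^{0.9}\rceil$, and let $Q$ be a uniform $n_1$-dimensional interval whose least set has size $\lfloor(n-n_1)/2\rfloor$. When $Q$ is identified with $2^{[n_1]}$, the family $\cF\cap Q$ lies in $\cW_{n_1}$. Give a set $X\in\cF\cap Q$ the capacity
\[
u_Q(X)=\frac{\binom n{|X|}}{M_n}\,\lambda_Q(\{X\}).
\]
The probability that $X\in Q$ is the size of its level in $Q$ divided by $\binom n{|X|}$. Hence $\EE[u_Q(X)\mathbf 1_{X\in Q}]=1/M_n$ for every $X\in\cF$.

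For each $Q$, put non-negative weights on the lifts of $\cA$ in $\cF\cap Q$ so that those containing any given $X$ have total weight at most $u_Q(X)$. Subject to this, maximize the sum $W_Q$ of all weights. The sets whose capacity is used up have total capacity at most $kW_Q$. By maximality the other sets contain no lift of $\cA$, so their $\lambda_Q$-mass is at most $C_0$. Among them, those with $\binom n{|X|}<\eps M_n/(4C_0)$ have total capacity at most $\eps/4$. Let $\cF_Q$ consist of the sets that remain, and let $\cE$ be the event that $\lambda_Q(\cF_Q)\ge\pi+\eps/4$. Then
\[
\sum_{X\in\cF\cap Q}u_Q(X)\le kW_Q+\frac\eps4+\Big(\pi+\frac\eps4\Big)+C_0\mathbf 1_\cE,
\]
and taking expectations gives $k\,\EE W_Q+C_0\PP(\cE)\ge\eps/4$.

\smallskip
\textbf{Case 1: $\EE W_Q\ge\eps/(8k)$.} Choose $\cH$ among the lifts of $\cA$ with probability proportional to its expected weight. For any $X\in\cS$,
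\[
\PP(\cS\subseteq\cH)\le\frac{8k}\eps\,\EE[u_Q(X)\mathbf 1_{\cS\subseteq Q}]=\frac{8k}{\eps M_n}\PP(\cS\subseteq Q\mid X\in Q)\le\frac{8k}{\eps M_n}\Big(\frac{3n_1}n\Big)^{\spn(\cS)}.
\]
The last step holds because all elements of $\bigcup\cS\setminus\bigcap\cS$ must be free, and $|X|,n-|X|\ge n/3$. If the left side is positive, then $\spn(\cS)=0$ or $\spn(\cS)\ge20s$. As $3n_1/n\le n^{-1/20}$, we obtain \eqref{spreadbound}.

\smallskip
\textbf{Case 2: $\PP(\cE)\ge\eps/(8C_0)$.} When $\cE$ occurs, apply Proposition~\ref{tube} to $\cF_Q$ in $Q$, with $\eps/4$ in place of $\eps$, to get $\Theta\subseteq Q$. Otherwise put $\Theta=\emptyset$. With probability at least $\eps/(8C_0N_0)$, the family $\cF_Q\cap\Theta$ contains a member of $\bH$. Condition on this event and let $\cH$ be such a member. It suffices to bound the unconditional probability $\PP(\cS\subseteq\Theta)$ when $|\cS|\le k$, $\spn(\cS)\le n_1$, and $\cS$ has a member $X$ with $\binom n{|X|}\ge\eps M_n/(4C_0)$.

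Regard $\cS$ as an ordered tuple. Let $O$ be its orbit under the permutations of $[n]$, and let $O_Q$ consist of the tuples of $O$ that lie in $Q$. The size of $O_Q$ does not depend on $Q$, and $\PP(\cS\subseteq Q)=|O_Q|/|O|$. The permutations of the free elements of $Q$ act transitively on $O_Q$, and $\Theta$ contains at most $N_0^k$ tuples of $O_Q$. Hence $\PP(\cS\subseteq\Theta\mid Q)\le N_0^k/|O_Q|$ when $\cS\subseteq Q$, and so $\PP(\cS\subseteq\Theta)\le N_0^k/|O|$. Finally, let $a=|X\setminus\bigcap\cS|$ and $b=|\bigcup\cS\setminus X|$, so that $a+b=\spn(\cS)\le n_1$. Counting the images of the chain $\bigcap\cS\subseteq X\subseteq\bigcup\cS$ gives
\[
|O|\ge\binom n{|X|}\binom{|X|}a\binom{n-|X|}b=\Omega\big(n^{\min\{\spn(\cS),s\}}M_n\big),
\]
which proves \eqref{spreadbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $\bH$ be any lift-closed class. For fixed $w$, each level within $w$ of $n/2$ has size $(1-o(1))M_n$. By the definition of $\pi(\bH)$, for a suitable $w=w(\bH,\eps)$ and all large $n$, these levels contain an $\bH$-free family of size at least $(\pi(\bH)-\eps)M_n$. By Theorem~\ref{spread}, no family of size at least $(\pi(\bH)+\eps)M_n$ is $\bH$-free. Therefore
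\begin{equation}\label{ex}
\max\{|\cF|:\cF\subseteq2^{[n]}\text{ is $\bH$-free}\}=(\pi(\bH)+o(1))M_n.
\end{equation}
Apply this to the class of copies of $P$ and to the class of induced copies of $P$.
\end{proof}

In the rest of the paper $k=|P|$. The proofs are written for copies, and they apply word for word to induced copies.

\subsection{Supersaturation - Theorem \ref{super} and Corollary \ref{diamond}}

We use two simple observations. First, for fixed $a$, each set lies in $O(n^a)$ subfamilies of $2^{[n]}$ of span at most $a$. Second, if $P$ is connected, then a copy of $P$ inside $L$ consecutive levels has span at most $(k-1)L$. Indeed, every element counted by the span distinguishes the two ends of some edge in a fixed spanning tree of the comparability graph of $P$.

\begin{proof}[Proof of Theorem \ref{super}]
Let $\bH^s$ be the class of copies of $P$ with span at least $s$. It is closed under lifts, and duplicating elements shows that it is non-empty. Put $c_s=\pi(\bH^s)$. This sequence is non-decreasing, and $c_s=\pi(P)$ whenever $\bH^s$ contains all copies, as it does for $s=1$.

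For (i), Theorem~\ref{spread} gives a random copy in $\cF$ that takes each value with probability at most $C/(n^sM_n)$. So there are at least $n^sM_n/C$ copies.

For (ii), take a largest $\bH^s$-free family. It has size $(c_s+o(1))M_n$ by \eqref{ex}. All copies of $P$ in it have span at most $s-1$, so there are $O(n^{s-1}M_n)$ of them.

If $P$ is connected and $s>(k-1)L$, then the $L$ middle levels are $\bH^s$-free, so $c_s\ge L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diamond}]
A family of span $a$ has at most $2^a$ members, and by Sperner's theorem its antichains have at most $M_a$ members. So every copy of $D_s$ has span at least $m_s$, and every induced copy has span at least $m_s^*$. Now apply Theorem~\ref{super}.
\end{proof}

\subsection{Containers and consequences - Theorems \ref{count} and \ref{random}}

For $\alpha>0$, let $\bH_\alpha$ be the class of those copies of $P$ in which every non-empty subfamily $\cS$ satisfies $\spn(\cS)\ge\alpha(|\cS|-1)$. The ratio $\spn(\cS)/(|\cS|-1)$ also appears in \cite{JLY,ALS}. Again $\bH_\alpha$ is a lift-closed class, and we put $\rho_i=\pi(\bH_{\alpha_i})$. This sequence is non-decreasing. As $\alpha_1=1/(k-1)$, the class $\bH_{\alpha_1}$ contains all copies, so $\rho_1=\pi(P)$. If $P$ is connected and $\alpha_i>L$, then the $L$ middle levels show that $\rho_i\ge L$.

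The containers are built in two phases, following \cite{BMT,CM}.

\begin{lemma}\label{final}
Let $\alpha,\eps>0$, and let $p\le1$ satisfy $p=\omega(n^{-\alpha})$. There is a collection of pairs $(\cT,\cC)$ of disjoint subfamilies of $2^{[n]}$ such that
\begin{itemize}
\item every $P$-free $\cF\subseteq2^{[n]}$ satisfies $\cT\subseteq\cF\subseteq\cT\cup\cC$ for some pair;
\item every pair has $|\cT|=O(n^{-\alpha}M_n)$ and $|\cC|\le(\pi(\bH_\alpha)+\eps)M_n$;
\item $\sum_{(\cT,\cC)}p^{|\cT|}\le\exp(o(pM_n))$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an integer $B\ge\pi(\bH_{\alpha+1})+\eps$, and let $s=\lceil(\alpha+1)k\rceil$. For every family $\cC$ with $|\cC|>(\pi(\bH_\alpha)+\eps)M_n$ we choose a random copy $\cH\subseteq\cC$ of $P$ as follows.

\smallskip
\textbf{Phase I: $|\cC|\ge BM_n$.} Split $\cC$ into $\lfloor|\cC|/(BM_n)\rfloor$ parts of size at least $BM_n$. Choose a part uniformly, and apply Theorem~\ref{spread} to it with the class $\bH_{\alpha+1}$. Put $q=n^{-\alpha-1}$.

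\smallskip
\textbf{Phase II: $|\cC|<BM_n$.} Apply Theorem~\ref{spread} to $\cC$ with the class $\bH_\alpha$. Put $q=n^{-\alpha}$.

\smallskip
In both phases $\PP(\cS\subseteq\cH)=O(q^{|\cS|-1}/|\cC|)$ for all non-empty $\cS$. So Corollary~\ref{container} gives a map $f_\cC$, with a constant $\delta>0$ that does not depend on $\cC$ or $n$.

Given a $P$-free $\cF$, start from $\cC_0=2^{[n]}$. As long as $|\cC_j|>(\pi(\bH_\alpha)+\eps)M_n$, let $\cT_j\subseteq\cF\cap\cC_j$ be the subset provided by the corollary, and put $\cC_{j+1}=f_{\cC_j}(\cT_j)\setminus\cT_j$. Let $\cC$ be the last family of the sequence, and let $\cT$ be the union of the pairwise disjoint families $\cT_j$. Then $\cT\cap\cC=\emptyset$ and $\cT\subseteq\cF\subseteq\cT\cup\cC$. Moreover, each $\cC_j$ is determined by $\cT_0,\dots,\cT_{j-1}$.

There are $O(\log n)$ rounds in Phase I. In each of them $|\cT_j|\le kn^{-\alpha-1}2^n=O(n^{-\alpha-1/2}M_n)$. Hence the number of possible outcomes of this phase is at most
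\[
\exp\big(O(n^{-\alpha-1/2}M_n\log^2n)\big)=\exp(o(pM_n)).
\]
There are $O(1)$ rounds in Phase II. In each of them $\cT_j$ consists of at most $u=kBn^{-\alpha}M_n$ sets, taken from an already determined family of size at most $BM_n$. As $u=o(pM_n)$, the sum of $p^{|\cT_j|}$ over the choices in one round is at most
\[
\sum_{0\le l\le u}\frac{(pBM_n)^l}{l!}\le\Big(\frac{epBM_n}u\Big)^u=\exp(o(pM_n)).
\]
Adding the sizes and multiplying these estimates over all rounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Apply Lemma~\ref{final} with $p=1$ and $\alpha=\alpha_1$. There are $2^{o(M_n)}$ pairs, and each accounts for at most $2^{(\pi(P)+\eps)M_n}$ families. As $\eps$ is arbitrary, this gives the upper bound. The lower bound is $2^{La(n,P)}$, which matches by Theorem~\ref{limit}. If $P$ is not an antichain, then a single level is $P$-free, so $\pi(P)\ge1$ and the last assertion follows.
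\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
For (i), apply Lemma~\ref{final} with $\alpha=\alpha_i$. Suppose that $\cP(n,p)$ has a $P$-free subfamily of size at least $(\rho_i+3\eps)pM_n$. Then some pair satisfies
\[
\cT\subseteq\cP(n,p)\qquad\text{and}\qquad|\cC\cap\cP(n,p)|\ge(\rho_i+2\eps)pM_n.
\]
For a fixed pair these events are independent. The first has probability $p^{|\cT|}$. By the Chernoff bound the second has probability at most $e^{-cpM_n}$, where $c=c(\rho_i,\eps)>0$. The sum over all pairs is at most $\exp(-(c-o(1))pM_n)=o(1)$.

For (ii) we use deletion, as in \cite{GNPV}. Let $\cF$ be a largest $\bH_{\alpha_i}$-free family. By \eqref{ex} and Chebyshev's inequality, $|\cF\cap\cP(n,p)|=(\rho_i+o(1))pM_n$ w.h.p. If $i=1$, then $\cF$ is $P$-free and we are done. Otherwise, every copy of $P$ in $\cF$ has a subfamily $\cS$ with $2\le|\cS|\le k$ and $\spn(\cS)/(|\cS|-1)<\alpha_i$. This ratio has denominator less than $k$, so it is at most $\alpha_{i-1}$. The expected number of such subfamilies of $\cF\cap\cP(n,p)$ is at most
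\[
\sum_{j=2}^kO\big(M_n\,n^{\alpha_{i-1}(j-1)}p^j\big)=o(pM_n).
\]
By Markov's inequality there are $o(pM_n)$ of them w.h.p. Removing one set from each leaves a $P$-free family of the required size.
\end{proof}

\end{document}
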